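\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vi}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Pot}{\mathsf{Pot}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
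\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title[Density of finite-gap potentials for KP-I]{The density of finite-gap potentials\\ for the periodic KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this work it is shown that every smooth, real, doubly periodic initial value for the KP-I equation is a $C^\infty$-limit of finite-gap potentials with the same periods. These potentials are given by theta functions of smooth curves, and their evolution is quasi-periodic in time. Neither the size of the data nor the ratio of the periods is restricted. The double points of the spectral curve of the vacuum are dense on the real line. All gaps outside a bounded region are closed by a Newton iteration, in which the correction of the potential is a contour integral. Commuting differential operators are then constructed for the limit, and the remaining singularities of its spectral curve are removed.
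\end{abstract}

\maketitle

\part{Introduction}

\section{Introduction}
\label{Se:intro}

The subject of this work is the approximation of real, doubly periodic solutions of the KP-I equation
\begin{equation}
\label{eq:KP}
(u_t-6uu_x+u_{xxx})_x=3u_{yy}
\end{equation}
by finite-gap solutions. By scaling we may suppose that the period in $x$ is $2\pi$. The period $T>0$ in $y$ is arbitrary. We put $\omega:=2\pi/T$ and $\T:=(\R/2\pi\Z)\times(\R/T\Z)$, and we use the customary phase space
$$ \Pot:=\Bigl\{\,u\in C^\infty(\T,\R)\Bigm|\int_0^{2\pi}u(x,y)\,\mathrm{d}x=0\text{ for all }y\,\Bigr\}\;. $$
With $D_x:=-i\partial_x$ and $D_y:=-i\partial_y$, the Lax operator of \eqref{eq:KP} is the non-stationary Schr\"odinger operator
$$ L_u:=D_y+D_x^2+u\;. $$

We first recall the history of the problem. For an integrable equation, the finite-gap solutions take the place of the trigonometric polynomials of the linear theory, so it is a basic question whether they are dense. For the KdV equation this was proved by \textsc{Marchenko} and \textsc{Ostrovskii} \cite{MO}. \textsc{Krichever} \cite{Kr77} obtained solutions of the KP equation from arbitrary compact Riemann surfaces, and \textsc{Dubrovin} and \textsc{Natanzon} \cite{DN} determined which of them are real and smooth. In \cite{Kr89}, Krichever proved that the finite-gap solutions are dense among the periodic solutions of KP-II, which is \eqref{eq:KP} with the opposite sign on the right.

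That theorem does not cover KP-I. Indeed the periodic KP-I equation has been regarded as non-integrable because of its resonances, see \textsc{Zakharov} and \textsc{Schulman} \cite{ZS}. In their survey \cite{KN}, \textsc{Krichever} and \textsc{Novikov} contrast it with the density theorem for KP-II, and count the meaning of this non-integrability among the most important unsolved problems on two-dimensional integrable systems. Recently \textsc{Liu}, \textsc{You} and \textsc{Yuan} \cite{LYY} parameterized finite-gap solutions of KP-I with prescribed periods, for fixed genus and small amplitude, under an irrationality condition on the periods if the genus exceeds $1$. We know of no earlier density theorem for KP-I, even for small data.

We prove the following. The finite-gap potentials are the real theta-functional ones, belonging to smooth curves and having the periods of $\T$ (Definition~\ref{D:finite}).

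\begin{thm}
\label{T:main}
For every $T>0$, the finite-gap potentials are dense in $\Pot$ with respect to the $C^\infty$-topology.
\end{thm}

\begin{cor}
\label{C:main}
\begin{enumerate}
\item The initial values of those global solutions of \eqref{eq:KP} on $\T$ which are quasi-periodic in time are dense in $\Pot$.
\item Every smooth solution $v:[0,t_0]\to\Pot$ of \eqref{eq:KP} is a limit in $C([0,t_0],L^2(\T))$ of finite-gap solutions with the same periods.
\end{enumerate}
\end{cor}

The plan of the proof is taken from the work of \textsc{Klein} on the sinh-Gordon equation (\cite{Klein}, Section~13). There the spectral data are compared asymptotically with those of the vacuum. No condition is imposed in a compact part of the spectral curve, and all the remaining gaps are closed simultaneously by an iteration which rests on an interpolation formula.

The obstacle to this plan is already visible for the vacuum $u=0$. Its Bloch solutions are $e^{ipx-ip^2y}$ with $p\in\C$. For $j\in\Z\setminus\{0\}$, the parameters $p$ and $p+j$ give the same multipliers if and only if $p$ is one of the numbers
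\begin{equation}
\label{eq:pjl}
p_{jl}:=-\frac{j^2+\omega l}{2j}\;,\qquad l\in\Z\;.
\end{equation}
For sinh-Gordon and for KP-II the corresponding double points form a discrete set, and one works in small domains around them. The points \eqref{eq:pjl} are \emph{dense} in $\R$. Moreover every remote branch of the curve meets the branches with small $p$, for which perturbation theory is not available when $u$ is large.

We therefore never look at an individual double point. The linearized problem is solved only on two lines $\IM p=\pm\kappa/2$. There it has no small divisors beyond a factor $1/\kappa$, because $L_u$ is self-adjoint. A Cauchy integral interpolates between the two lines. The error of this interpolation does not depend on $p$, so it is a function of $(x,y)$, and it is exactly the required correction of the potential. This mechanism is akin to the dressing method of \textsc{Zakharov} and \textsc{Shabat} \cite{ZSh}. Newton iterations with correction terms and shrinking domains of analyticity go back to \textsc{Moser} \cite{Mo66,Mo67}.

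The work is organized as follows. Section~\ref{Se:finite} recalls the finite-gap solutions. In Sections~\ref{Se:symbols} and \ref{Se:asymp} we conjugate $L_v$, for a trigonometric polynomial $v$, to an operator which is almost diagonal for large $|p|$. The iteration is carried out in Section~\ref{Se:closing}. For its limit, the Bloch function is holomorphic at $p=\infty$ (Section~\ref{Se:bloch}), and this yields commuting differential operators (Section~\ref{Se:commuting}). In Section~\ref{Se:regular} we use the freedom left in the iteration to remove non-real singularities of the spectral curve. Section~\ref{Se:data} identifies the spectral data and completes the proof.

\section{Finite-gap potentials}
\label{Se:finite}

By \emph{real spectral data} we mean the following objects.
\begin{itemize}
\item[(a)] A compact Riemann surface $\Gamma$ of genus $g$ with an anti-holomorphic involution $\tau$, whose fixed point set $\Gamma_\R$ divides $\Gamma$ into two parts $\Gamma_\pm$.
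\item[(b)] A point $\infty\in\Gamma_\R$ and a local coordinate $1/p$ at $\infty$ with $p\circ\tau=\bar p$.
\item[(c)] A positive divisor $\mathfrak D$ of degree $g$ on $\Gamma\setminus\{\infty\}$, such that $\mathfrak D+\tau\mathfrak D-2\infty$ is the divisor of a meromorphic differential $\Omega$ which is non-negative on the oriented boundary of $\Gamma_+$.
\end{itemize}

\begin{thm}[Krichever \cite{Kr77,Kr89}, Dubrovin--Natanzon \cite{DN}]
\label{T:known}
For real spectral data and $(x,y,t)\in\R^3$ there is exactly one meromorphic function $\psi$ on $\Gamma\setminus\{\infty\}$ with pole divisor $\leq\mathfrak D$ such that
$$ \psi=e^{i(px-p^2y+4p^3t)}\bigl(1+\xi(x,y,t)\,p^{-1}+O(p^{-2})\bigr)\quad\text{near }\infty\;. $$
The function $u:=2i\,\partial_x\xi$ is a real, smooth, quasi-periodic solution of \eqref{eq:KP}. In terms of the theta function of $\Gamma$ it has the form
$$ u=-2\,\partial_x^2\log\theta(xU_1+yU_2+tU_3+U_0)+\mathrm{const}\;. $$
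\end{thm}

The sign condition in (c) is what gives uniqueness for all real $(x,y,t)$. If $\chi$ is the difference of two such functions, then $\chi\cdot\overline{\chi\circ\tau}\cdot\Omega$ is holomorphic on $\Gamma$ and non-negative on $\partial\Gamma_+$, so it vanishes by Stokes' theorem.

\begin{Def}
\label{D:finite}
The solutions in Theorem~\ref{T:known} are the \emph{finite-gap solutions}. A \emph{finite-gap potential} is the value at $t=0$ of a finite-gap solution which lies in $\Pot$ for every $t$.
\end{Def}

\part{Closing the gaps}

\section{Symbols and normal forms}
\label{Se:symbols}

Let $\calP\subset\C$ be a strip $|\IM p|<\kappa$, an exterior region $|\IM p|>\kappa$, or a pair of lines $|\IM p|=\kappa$. A \emph{symbol} on $\calP$ of width $\sigma$ is a sequence $a=(a_j(y,p))_{j\in\Z}$ of functions which are $T$-periodic and holomorphic in $|\IM y|<\sigma$, and holomorphic in $p\in\calP$ (on lines: measurable in $p$). It stands for the operator $e^{ipx}\mapsto\sum_ja_j(y,p)e^{i(p+j)x}$. Accordingly we define
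$$ (ab)_j(y,p):=\sum_na_{j-n}(y,p+n)\,b_n(y,p)\;,\qquad (a^*)_j(y,p):=\overline{a_{-j}(\bar y,\bar p+j)}\;. $$
Functions on $\T$ are the symbols which do not depend on $p$, and such a symbol is self-adjoint if and only if the function is real. We write $(D_xa)_j:=ja_j$, and $D_ya$ for the derivative of the entries. The commutator with $L_0$ is the derivation
\begin{equation}
\label{eq:ad}
[L_0,a]_j=(D_y+j^2+2jp)\,a_j\;,
\end{equation}
and $[L_0,a]^*=-[L_0,a^*]$ holds. We read $S^{-1}L_0S$ as $L_0+S^{-1}[L_0,S]$. With $G:=[L_0+V,X]$, Taylor's formula gives
\begin{equation}
\label{eq:taylor}
e^{-X}(L_0+V)e^X=L_0+V+G+\int_0^1(1-s)\,e^{-sX}[G,X]e^{sX}\,\mathrm{d}s\;.
\end{equation}

We put $\langle p\rangle:=1+|\RE p|$, and for $m\in\{0,1,2\}$
$$ \|a\|_{\sigma,m}:=\sum_je^{\sigma|j|}\sup_{p\in\calP,\ |\IM y|<\sigma}\langle p\rangle^m\,|a_j(y,p)|\;. $$
Let $0<\sigma'<\sigma\leq1$. From $\langle p\rangle\leq\langle p+n\rangle(1+|n|)$ and Cauchy's inequality we obtain, with an absolute constant $C$,
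\begin{equation}
\label{eq:norms}
\begin{aligned}
\|ab\|_{\sigma,m}&\leq\|a\|_{\sigma,0}\,\|b\|_{\sigma,m}\;,\\
\|ab\|_{\sigma',m}&\leq C(\sigma-\sigma')^{-2}\,\|a\|_{\sigma,m}\,\|b\|_{\sigma,0}\;,\\
\|D_x^2a\|_{\sigma',m}+\|D_ya\|_{\sigma',m}&\leq C(\sigma-\sigma')^{-2}\,\|a\|_{\sigma,m}\;.
\end{aligned}
\end{equation}
Also $\|a^*\|_{\sigma,0}=\|a\|_{\sigma,0}$. For the strip $|\IM p|<\kappa$ and $\sigma=\kappa^2$ we denote the norm by $|a|_{\kappa,m}$.

For $k\in\calP$ let $a[k]$ be the matrix with index set $k+\Z$ whose entry at $(p+j,p)$ is $a_j(y,p)$. Then $(ab)[k]=a[k]\,b[k]$, and the norm of $a[k]$ on $\ell^2$ is at most $\|a\|_{\sigma,0}$. Given $R\geq1$, we divide $k+\Z$ into \emph{blocks}: the points with $|\RE p|\leq R$ form one block, and every other point is a block by itself. The entries between different blocks make up the \emph{outer part}
$$ a^{\out}_j(y,p):=\begin{cases}a_j(y,p)&\text{if $j\neq0$ and }\max\{|\RE p|,|\RE p+j|\}>R\;,\\0&\text{otherwise\;.}\end{cases} $$
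It is only piecewise holomorphic in $p$, but the norms apply to it. Closing the remote gaps will mean making the outer part vanish.

\begin{Def}
\label{D:normal}
Let $0<\kappa\leq\frac1{16}$ and $1\leq R\leq2/\kappa$. A \emph{$(\kappa,R,\eps)$-normal form} $(u,S,V)$ consists of $u\in\Pot$ and symbols $S,V$ on $|\IM p|<\kappa$ of width $\kappa^2$ with
$$ S^*=S^{-1}\;,\qquad S^{-1}L_uS=L_0+V\;,\qquad|V^{\out}|_{\kappa,1}\leq\eps\;, $$
such that its \emph{size}
$$ \beta:=\max\bigl\{|S-1|_{\kappa,0},\ |V_0|_{\kappa,0},\ |\partial_pV|_{\kappa,0},\ \kappa|u|_{\kappa,0},\ \kappa|V|_{\kappa,0},\ \kappa|\partial_yV|_{\kappa,0}\bigr\} $$
is at most $\frac1{16}$. Here $V_0$ is the diagonal part ($j=0$) of $V$.
\end{Def}

In this situation $V^*=V$, so $V[k]$ is Hermitian for real $k$ and $y$. Its imaginary part, in the sense of operators, therefore satisfies
\begin{equation}
\label{eq:imV}
\|\IM V[k]\|\leq\beta\,\bigl(|\IM k|+\kappa^{-1}|\IM y|\bigr)\;.
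\end{equation}

\section{The basic asymptotic normal form}
\label{Se:asymp}

The starting point of the iteration is obtained by the usual averaging procedure at high energy.

\begin{prop}
\label{P:start}
Let $v\in\Pot$ be a trigonometric polynomial, and let $N$ be a positive integer. For all large $\Lambda$ there is a $(\Lambda^{-2},\Lambda^2,\Lambda^{-2N})$-normal form $(v,S,V)$ of size $O(1/\Lambda)$.
\end{prop}

\begin{proof}
Put $\varpi(p):=\Lambda+|\RE p|$. Let $\calS^n$ be the space of families of symbols on $|\IM p|<\Lambda$, indexed by $\Lambda\geq1$ and entire in $y$, such that for every $\sigma>0$
$$ |a_j(y,p)|\leq C_\sigma\,e^{-\sigma|j|}\,\varpi(p)^{-n}\quad\text{for }|\IM y|<\sigma $$
with $C_\sigma$ independent of $\Lambda$. We call $a$ \emph{localized} if $\Lambda^{-m}a\in\calS^m$ for all $m\geq0$. Because of $\varpi(p)\leq\varpi(p+j)(1+|j|)$ we have $\calS^n\calS^m\subset\calS^{n+m}$. Moreover $D_y\calS^n\subset\calS^n$, and $e^X-1\in\calS^1$ for $X\in\calS^1$.

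We show by induction on $n$ that there is $S\in1+\calS^1$ with $S^*=S^{-1}$ and
$$ S^{-1}L_vS=L_0+V\;,\qquad V=d+b+r\;, $$
where $d\in\calS^1$ is diagonal, $b$ is localized with $b_0=0$, $r\in\calS^n$ with $r_0\in\calS^1$, and all three are self-adjoint. For $n=0$ take $S=1$ and $r=v$. For the induction step we abbreviate $q:=p+j/2$ and put
\begin{equation}
\label{eq:average}
X_j:=-\frac{1-e^{-q^2/\Lambda^2}}{2jq}\,r_j\quad(j\neq0)\;,\qquad X_0:=0\;.
\end{equation}
Then $X\in\calS^{n+1}$ and $X^*=-X$. By \eqref{eq:ad} we have for $j\neq0$
$$ r_j+[L_0,X]_j=e^{-q^2/\Lambda^2}r_j+D_yX_j\;. $$
The first term on the right is localized. We add it to $b$, add $r_0$ to $d$, and replace $S$ by $Se^X$. All the other new terms in \eqref{eq:taylor} lie in $\calS^{n+1}$, and they form the new $r$.

Now take $n=2N+2$, $R=\Lambda^2$ and $\kappa=\Lambda^{-2}$. Since $V$ is bounded on $|\IM p|<\Lambda$, Cauchy's inequality gives $|\partial_pV|_{\kappa,0}=O(1/\Lambda)$. Hence the size is $O(1/\Lambda)$. We have $|r|_{\kappa,1}=O(\Lambda^{1-n})$. At the entries of the outer part, $\varpi(p)(1+|j|)\geq\Lambda^2$ holds, and therefore $|b^{\out}|_{\kappa,1}=O(\Lambda^{2-m})$ for every $m\geq1$. Thus $|V^{\out}|_{\kappa,1}\leq\Lambda^{-2N}$ for large $\Lambda$.
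\end{proof}

\section{The iteration}
\label{Se:closing}

The following lemma is the central step. The additional perturbation $\vartheta$ in (1), and part (2), will be needed only in Section~\ref{Se:regular}.

\begin{lem}
\label{L:step}
There is an absolute constant $c\geq1$ with the following property. Let $(u,S,V)$ be a $(\kappa,R,\eps)$-normal form of size $\beta$ with $\beta+\kappa^{-c}\eps\leq\frac1{16}$, and let $0<\eta\leq1$ satisfy $e^{-\eta/\kappa}\leq\eps^2$. Then there is $w\in\Pot$ such that:
\begin{enumerate}
\item For every $\vartheta\in\Pot$ with $|\vartheta|_{\kappa,0}\leq\eps^2$ there is a $(\kappa/4,R+\eta,\kappa^{-c}\eps^2)$-normal form $(u',S',V')$ with $u'=u+w+\vartheta$. Its size is at most $\beta+\kappa^{-c}\eps$, and the norms $|\cdot|_{\kappa/4,0}$ of $u'-u$, $S'-S$ and $V'-V$ are at most $\kappa^{-c}\eps$.
\item There are symbols $X,Q$ on $|\IM p|>\kappa$ of width $\sigma=\kappa^2/2$, with $[L_0,X]$ of finite norm, such that
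$$ e^{-X}L_{u+w}\,e^X=L_u+Q\;,\qquad\|X\|_{\sigma,0}\leq\kappa^{-c}\eps\;,\qquad\|Q\|_{\sigma,0}\leq\kappa^{-c}\eps^2\;. $$
\end{enumerate}
\end{lem}

\begin{proof}
We write $a=O_m(\delta)$ if $\|a\|_{\sigma,m}\leq\kappa^{-C}\delta$ with an absolute constant $C$. The width $\sigma$ is initially $\kappa^2$. We use \eqref{eq:norms} a bounded number of times, and each time we decrease $\sigma$ by a small fixed fraction of $\kappa^2$, so that $\sigma\geq\kappa^2/2$ throughout. Absolute constants and powers of $R$ are absorbed in $\kappa^{-C}$. In particular $u$, $S^{\pm1}$ and $V$ are $O_0(1)$.

\emph{Step 1. The part of $V$ to be removed.}
The function
$$ \chi(p):=\frac12\left(\tanh\frac{p+R+\eta/2}{\kappa}-\tanh\frac{p-R-\eta/2}{\kappa}\right) $$
is holomorphic and bounded by an absolute constant on $|\IM p|<\kappa$. It is $1+O(\eps^2)$ for $|\RE p|\leq R$, and $O(\eps^2)$ for $|\RE p|\geq R+\eta$. We define a self-adjoint holomorphic symbol $F$ by
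$$ F_j:=\bigl(1-\chi(p)\chi(p+j)\bigr)V_j\quad(j\neq0)\;,\qquad F_0:=0\;. $$
Then $F^{\out}=O_1(\eps)$ and $F^{\inn}:=F-F^{\out}=O_2(\eps^2)$. The outer part of $V-F$ with respect to $R+\eta$ is $O_1(\eps^2)$.

\emph{Step 2. The linearized equation on two lines.}
On $|\IM p|=\kappa/2$ we solve
\begin{equation}
\label{eq:homological}
[L_0+V-V^{\out},Y]=-F^{\out}\;,\qquad Y=Y^{\out}\;.
\end{equation}
Fix $k$ on one of the lines. For a block $I$ let $H_I$ be the sum of $\mathrm{diag}(p^2)_{p\in I}$ and the compression of $V[k]$ to $I$. Equation~\eqref{eq:homological} decomposes into the finite systems
\begin{equation}
\label{eq:blocks}
D_yY_{II'}+\mathbf H\,Y_{II'}=-F_{II'}\quad(I\neq I')\;,\qquad\mathbf H\,Y_{II'}:=H_IY_{II'}-Y_{II'}H_{I'}\;.
\end{equation}
We use the Hilbert--Schmidt norm on $I\times I'$-matrices. The terms $\mathrm{diag}(p^2)$ contribute to $\IM\mathbf H$ the multiplication of the entry $(p+j,p)$ by $2j\IM k=\pm j\kappa$. The blocks are disjoint intervals, so $j$ is non-zero and of one sign on $I\times I'$. By \eqref{eq:imV}, the contribution of $V$ to $\IM\mathbf H$ has norm at most $\kappa/4$. Hence either $\IM\mathbf H\geq\kappa/2$ for all $|\IM y|<\kappa^2$, or $\IM\mathbf H\leq-\kappa/2$ for all these $y$.

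Consequently the propagator of \eqref{eq:blocks} along a horizontal line in the $y$-plane decays at the rate $\kappa/2$ in one direction. Integration over a half-line gives a unique periodic solution. It is holomorphic in $y$, and
$$ \sup_y\|Y_{II'}\|\leq\frac2\kappa\,\sup_y\|F_{II'}\|\;. $$
One of the two blocks is a single point. So $I\times I'$ has at most $2R+1$ entries, and $j$ and $p$ vary by at most $2R$ among them. As $e^{2R\kappa^2}\leq2$, it follows that $Y=O_1(\eps)$. We have $Y_0=0$, and for $j\neq0$ the equation reads
$$ 2jp\,Y_j=-F^{\out}_j-(D_y+j^2)Y_j-[V-V^{\out},Y]_j\;. $$
This improves the estimate to $Y=O_2(\eps)$. Uniqueness implies $Y^*=-Y$.

Put $Z:=F^{\inn}+[V^{\out},Y]=O_2(\eps^2)$, and write $\wt a:=SaS^{-1}$. On the two lines we now have
\begin{equation}
\label{eq:lines}
[L_u,\wt Y]=-\wt F+\wt Z\;.
\end{equation}

\emph{Step 3. Interpolation.}
Let $\gamma$ be the positively oriented boundary of the strip $|\IM q|<\kappa/2$. For $p\notin\gamma$ put
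$$ (\calC a)_j(y,p):=\frac1{2\pi i}\int_\gamma\frac{a_j(y,q)}{q-p}\,\mathrm{d}q\;. $$
If $\mathrm{dist}(p,\gamma)\geq\kappa/8$, then $\int_\gamma\langle q\rangle^{-2}|q-p|^{-1}|\mathrm{d}q|\leq C\kappa^{-1}\langle p\rangle^{-1}$. Hence
$$ X:=\calC\wt Y=O_1(\eps)\qquad\text{and}\qquad\calC\wt Z=O_1(\eps^2) $$
are holomorphic symbols, both on $|\IM p|<3\kappa/8$ and on $|\IM p|>\kappa$. The symbol $\wt F=O_1(\eps)$ is holomorphic on $|\IM p|<\kappa$, so $\calC\wt F$ equals $\wt F$ between the lines and $0$ outside.

The operator $\calC$ commutes with $*$, $D_x$ and $D_y$. It also commutes with left and right multiplication by $u$, because $u$ does not depend on $p$ and $\gamma$ is invariant under real translations. For the remaining term $2jp$ of \eqref{eq:ad} we use $\frac q{q-p}=\frac p{q-p}+1$. We obtain $\calC[L_u,\wt Y]=[L_u,X]+w$, where
\begin{equation}
\label{eq:w}
w:=\frac1{\pi i}\int_\gamma D_x\wt Y\,\mathrm{d}q=O_0(\eps)
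\end{equation}
does not depend on $p$. Thus \eqref{eq:lines} gives
\begin{equation}
\label{eq:solved}
[L_u,X]+w=\begin{cases}-\wt F+\calC\wt Z&\text{for }|\IM p|<\kappa/2\;,\\ \calC\wt Z&\text{for }|\IM p|>\kappa/2\;.\end{cases}
\end{equation}
We have $X^*=-X$, and $F$ and $Z$ are self-adjoint. So $w$ is real by \eqref{eq:solved}, and $w_0=0$ by \eqref{eq:w}. Hence $w\in\Pot$.

\emph{For (2).}
We take $c$ so large that $\|X\|_{\sigma,0}\leq1$. On $|\IM p|>\kappa$, Equation~\eqref{eq:solved} gives $G:=[L_{u+w},X]=-w+O_1(\eps^2)$. Hence $[G,X]=O_1(\eps^2)$, and the claim follows from \eqref{eq:taylor}.

\emph{For (1).}
We work on $|\IM p|<3\kappa/8$. Let $X^\vartheta$ be defined by \eqref{eq:average} with $\Lambda=1$ and $r=\vartheta$. Then $X^\vartheta$ is skew-adjoint, and both $X^\vartheta$ and
$$ [L_u,X^\vartheta]+\vartheta=\bigl(e^{-(p+j/2)^2}\vartheta_j\bigr)_j+D_yX^\vartheta+[u,X^\vartheta] $$
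are $O_1(\eps^2)$. With $X':=X+X^\vartheta$ we thus have $[L_{u'},X']=-w-\vartheta-\wt F+O_1(\eps^2)$, and \eqref{eq:taylor} yields
$$ e^{-X'}L_{u'}\,e^{X'}=L_u-\wt F+O_1(\eps^2)\;. $$
For $S':=e^{X'}S$ it follows that $V'=V-F+O_1(\eps^2)$. By Step~1, the outer part of $V'$ with respect to $R+\eta$ is $O_1(\eps^2)$. The differences $u'-u$, $S'-S$ and $V'-V$ are $O_0(\eps)$. By Cauchy's inequality the same is true for $\partial_p(V'-V)$ and $\partial_y(V'-V)$ on $|\IM p|<\kappa/4$. This proves (1) for a suitable $c$.
\end{proof}

\begin{rem}
For the vacuum, the equation $[L_0,Y]=-F$ is solved by dividing the $l$-th Fourier coefficient $F_{jl}(p)$ of $F_j$ by $-2j(p-p_{jl})$. Formula~\eqref{eq:w} then gives $\wh w(j,l)=-F_{jl}(p_{jl})$. So the contour integral corrects the potential at all double points at once.
\end{rem}

We now fix a trigonometric polynomial $v\in\Pot$ and an integer $N\geq2c+2$. For large $\Lambda$ and $\nu\geq0$ we put
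$$ \kappa_\nu:=4^{-\nu}\Lambda^{-2}\;,\quad\eps_\nu:=\kappa_0^{N(3/2)^\nu}\;,\quad R_\nu:=\Lambda^2+1-2^{-\nu}\;,\quad\delta_\nu:=\kappa_\nu^{-c}\eps_\nu\;. $$
Then $\eps_\nu\leq\kappa_\nu^N$, and therefore
$$ \delta_\nu\leq\kappa_\nu\,\eps_\nu^{1/2}\;,\qquad\delta_{\nu+1}\leq\delta_\nu/2\;,\qquad\kappa_\nu^{-c}\eps_\nu^2\leq\eps_{\nu+1}\;. $$
For $\eta_\nu:=R_{\nu+1}-R_\nu$ we have $\eta_\nu/\kappa_\nu=2^{\nu-1}\Lambda^2$, so $e^{-\eta_\nu/\kappa_\nu}\leq\eps_\nu^2$ holds for all $\nu$ if $\Lambda$ is large.

Thus we can start from Proposition~\ref{P:start} and apply Lemma~\ref{L:step}(1) indefinitely. At stage $\nu$ we are free to choose a \emph{kick} $\vartheta_\nu\in\Pot$ with $|\vartheta_\nu|_{\kappa_\nu,0}\leq\eps_\nu^2$. We obtain $(\kappa_\nu,R_\nu,\eps_\nu)$-normal forms $(u_\nu,S_\nu,V_\nu)$, whose sizes are $O(1/\Lambda)$ uniformly in $\nu$. By Cauchy's inequality, $\|u_{\nu+1}-u_\nu\|_{C^m}\leq C_m\kappa_\nu^{-2m}\delta_\nu$, and this is summable for every $m$. So $u_\nu$ converges in $C^\infty$ to some $u\in\Pot$, which we call the \emph{limit potential} of the sequence of kicks. It satisfies
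\begin{equation}
\label{eq:limit}
\|u-u_\nu\|_\infty\leq2\delta_\nu\;,\qquad\text{and}\qquad\|u-v\|_{C^m}\leq C_m\Lambda^{-2}\quad\text{if }N\geq2m+c+1\;.
\end{equation}

\part{The spectral data of the limit potentials}

\section{The Bloch function near infinity}
\label{Se:bloch}

We give $\T$ the measure of total mass $1$, and write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product of $L^2(\T)$. Put
$$ K_u(p):=e^{-ipx}L_u\,e^{ipx}-p^2=D_y+D_x^2+2pD_x+u\;. $$
The operator $K_0(p)$ multiplies $e^{i(jx+\omega ly)}$ by $\omega l+j^2+2jp$. For $\IM p\neq0$, the operator $K_u(p)$ is closed on the fixed domain
$$ \calD:=\{\,f\in L^2(\T)\mid D_xf,\ (D_y+D_x^2)f\in L^2(\T)\,\}\;, $$
and it has compact resolvent. By Fourier expansion in $x$ we let the matrices $a[p]$ act on $L^2(\T)$. If $a$ and $[L_0,a]$ have finite norm, then $a[p]$ has a bounded commutator with $K_0(p)$. Hence it is also a bounded operator on $\calD$, which depends holomorphically on $p$.

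We will twice use the following form of the maximum principle.

\begin{lem}
\label{L:max}
Let $f$ be holomorphic on $\{|p|>\rho\}\cup\{\infty\}$ with values in a Hilbert space. If $\|f(p)\|\leq M|\IM p|^{-n}$ for $|p|=2\rho$, then $\|f(p)\|\leq C_{n,\rho}M$ for $|p|\geq3\rho$.
\end{lem}

\begin{proof}
Apply the maximum principle to $(1-4\rho^2/p^2)^nf(p)$. On $|p|=2\rho$ we have $|1-4\rho^2/p^2|=|\IM p|/\rho$.
\end{proof}

\begin{prop}
\label{P:bloch}
If $\Lambda$ is large enough, then for every limit potential $u$ there are $\rho>0$ and holomorphic functions $\vi$ and $e$ on $\{|p|>\rho\}\cup\{\infty\}$, with values in $C^\infty(\T)$ and $\C$ respectively, such that:
\begin{enumerate}
\item $K_u(p)\vi(p)=e(p)\vi(p)$, $\int_\T\vi(p)=1$, $\vi(\infty)=1$ and $e(\infty)=0$.
\item For non-real $p$ and smooth $f$ with $\int_\T f=0$ we have
$$ \|f\|\leq C\max\{1,|\IM p|^{-1}\}\,\bigl\|(K_u(p)-e(p))f\bigr\|\;. $$
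\end{enumerate}
\end{prop}

\begin{proof}
Let $P_-,P_0,P_+$ be the projections of $L^2(\T)$ onto the modes $e^{ijx}$ with $j<0$, $j=0$ and $j>0$. Let $\Pi_*$ be the projection onto the constants. Let $p$ be non-real with $|p|>\rho:=\Lambda^3$, and put $r:=\frac12\min\{|\IM p|,\omega\}$.

\emph{Step 1.} We claim that there is an invertible operator $S$ with
\begin{equation}
\label{eq:model}
S^{-1}K_u(p)\,S=K_0(p)+U+Z\;,
\end{equation}
where $U$ commutes with $P_\pm$ and $P_0$, satisfies $\|\IM U\|\leq|\IM p|/4$, and acts on the range of $P_0$ as a function $U_0(y)$. Moreover $\|S^{\pm1}-1\|$, $\|U_0\|_\infty$ and $\|Z\|/r$ are $O(1/\Lambda)$.

If $\kappa_{\nu+1}\leq|\IM p|<\kappa_\nu$, we take $S=S_\nu[p]$ and $U=(V_\nu-V_\nu^{\out})[p]$. The point $p$ is a block by itself, so $U$ commutes with the projections. By \eqref{eq:limit} we have $\|Z\|\leq C\delta_\nu$, so $\|Z\|/r\leq C\eps_\nu^{1/2}$. The other conditions follow from \eqref{eq:imV} and the bound on the size.

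If $|\IM p|\geq\kappa_0$, we take the self-adjoint operator $U=P_-vP_-+P_+vP_+$. With respect to the modes $e^{ijx}$, the matrix of $v-U$ has only finitely many non-zero entries, none of them on the diagonal. Let $X$ be obtained by dividing its entry $(j',j)$ by $-(j'-j)(2p+j'+j)$. Then $[K_0(p),X]=U-v+D_yX$, and $X$ and $D_yX$ are $O(1/|p|)$. For $S=e^X$ we get $\|Z\|\leq C(\Lambda^{-3}+\delta_0)$, whereas $r\geq\Lambda^{-2}/2$. This proves the claim.

\emph{Step 2.} Let $e^0$ be the mean of $U_0$, and put $h(y):=\exp\bigl(-i\int_0^y(U_0-e^0)\bigr)$. On the range of $P_0$, the operator $K_0(p)+U$ equals $h(D_y+e^0)h^{-1}$, and its spectrum is $e^0+\omega\Z$. For $|z-e^0|\leq r$, the imaginary part of $K_0(p)+U-z$ on the range of $P_\pm$ is definite, with modulus at least
$$ 2|\IM p|-\|\IM U\|-|\IM e^0|-r\geq|\IM p|\;. $$
So the disc $|z-e^0|\leq r$ contains only the simple eigenvalue $e^0$ of $K_0(p)+U$. Its Riesz projection is $h\Pi_*h^{-1}$, and the resolvent is bounded by $C/|z-e^0|$ in the disc.

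By the Neumann series, $K_u(p)$ also has exactly one eigenvalue $e(p)$ in this disc, and it is simple. Its Riesz projection $\Pi(p)$ satisfies
\begin{equation}
\label{eq:riesz}
\|\Pi(p)-Sh\Pi_*h^{-1}S^{-1}\|\leq C\|Z\|/r\;,\qquad|e(p)-e^0|\leq C\|Z\|\;.
\end{equation}
The resolvent of $K_u(p)$ is bounded by $C/r$ on the boundary circle. Integrating over that circle we get, for $f\in\calD$,
\begin{equation}
\label{eq:reduced}
\|f-\Pi f\|=\left\|\frac1{2\pi i}\oint\frac{(K_u-z)^{-1}(K_u-e)f}{z-e}\,\mathrm{d}z\right\|\leq\frac Cr\,\|(K_u-e)f\|\;.
\end{equation}

\emph{Step 3.} For large $\Lambda$ we have $\|\Pi(p)-\Pi_*\|<\frac14$. At most one eigenvalue of $K_u(p)$ can have this property, because two such projections have a non-zero product. By analytic perturbation theory, $\Pi$ and $e$ are therefore holomorphic off the real axis.

Let $\Pi_\nu(p)$ be the projection $Sh\Pi_*h^{-1}S^{-1}$ formed from the $\nu$-th normal form. It is continuous on the whole strip $|\IM p|<\kappa_\nu$, and $\|\Pi_{\nu+1}-\Pi_\nu\|\leq C\delta_\nu$ holds on $|\IM p|<\kappa_{\nu+1}$. Together with \eqref{eq:riesz} this gives
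$$ \|\Pi(p)-\Pi_\nu(p)\|\leq C\eps_\nu^{1/2}\quad\text{for }0<|\IM p|<\kappa_\nu\;. $$
Hence $\Pi$ extends continuously across the real axis. The same argument applies to $e$. By Morera's theorem both are holomorphic on $|p|>\rho$. They are bounded, so they are holomorphic at $\infty$ as well.

\emph{Step 4.} Put $\vi:=\Pi1/\int_\T\Pi1$. By continuity, the eigenvalue equation holds in the sense of distributions for all $|p|>\rho$. Its terms of order $p$ give $D_x\vi(\infty)=0$. The $x$-mean of its terms of order $1$ gives $D_y\vi(\infty)=e(\infty)\vi(\infty)$. As $\int_\T\vi=1$, it follows that $e(\infty)=0$ and $\vi(\infty)=1$. If $\int_\T f=0$, then $\Pi f=-\vi\int_\T(f-\Pi f)$, and so \eqref{eq:reduced} implies (2).

Finally, on $|p|=2\rho$ we have
$$ 1+|\omega l+j^2+2jp|\geq C^{-1}|\IM p|\,(1+|j|+|l|)^{1/2}\;. $$
Repeated use of $K_0\vi=(e-u)\vi$ gives $\|\vi\|_{H^m}\leq C_m|\IM p|^{-2m}$ on this circle. We apply Lemma~\ref{L:max} to the partial Fourier sums of $\vi$. It shows that $\vi$ is bounded, hence holomorphic, in every $H^m(\T)$ for $|p|>3\rho$. We replace $\rho$ by $3\rho$.
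\end{proof}

\section{Commuting differential operators}
\label{Se:commuting}

We show next that the vector fields of the KP hierarchy span a space of finite dimension at a limit potential. The idea of deriving finite type from a compactness property of these fields is that of \textsc{Pinkall} and \textsc{Sterling} \cite{PS}. The formal calculus is the standard one, see \cite{SW}.

\begin{prop}
\label{P:commuting}
Let $u$ be a limit potential. For all large $n$ there are monic, formally self-adjoint differential operators $A,B$ in $D_x$, of orders $n$ and $n+1$ and with coefficients in $C^\infty(\T)$, such that $A$, $B$ and $L_u$ commute with each other. They act on $e^{ipx}\vi(p)$ by convergent Laurent series $a(p)=p^n+\dotsb$ and $b(p)=p^{n+1}+\dotsb$ with real coefficients.
\end{prop}

\begin{proof}
Expand $\vi=\sum_{s\geq0}\xi_sp^{-s}$, and consider the formal pseudo-differential operator $W:=\sum_s\xi_sD_x^{-s}$. By Proposition~\ref{P:bloch}(1),
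$$ L_uW=W\calN\qquad\text{with}\qquad\calN:=D_y+D_x^2+e(D_x)\;. $$
For real $p$ the operator $K_u(p)$ is symmetric, so $e(p)$ is real. Hence $\calN^*=\calN$.

Every operator $\sum_{s\leq m}f_sD_x^s$ with $f_s\in C^\infty(\T)$ which commutes with $\calN$ has constant coefficients. Indeed, the two leading orders of the commutator give $D_xf_m=0$ and $D_yf_m+2D_xf_{m-1}=0$. The $x$-mean of the second equation shows that $f_m$ is constant. We subtract $f_mD_x^m$ and continue.

In particular $W^*W$ has constant coefficients. So $\calL:=WD_xW^{-1}$ is formally self-adjoint, and it commutes with $L_u$. For $q\in\R[p]$ let $A_q$ be the differential part of $q(\calL)$. Then
$$ w_q:=[L_u,A_q]=[L_u,A_q-q(\calL)] $$
is a function, namely $-2D_x$ applied to the coefficient of $D_x^{-1}$ in $q(\calL)$. Its $x$-mean vanishes, and it is purely imaginary because $A_q^*=A_q$. We claim that there is a constant $C$, \emph{independent of $q$}, with
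\begin{equation}
\label{eq:compact}
\sum_{j\neq0,\ l}p_{jl}^2\,|\wh w_q(j,l)|^2\leq C\,\|w_q\|^2\;.
\end{equation}

The function $f_1(p):=e^{-ipx}(A_q-q(p))\,e^{ipx}\vi(p)$ is holomorphic on $|p|>\rho$. Its Laurent series is the symbol of $(A_q-q(\calL))W$, so $f_1(\infty)=0$. Hence $f:=f_1-\vi\int_\T f_1$ has mean zero, vanishes at $\infty$, and satisfies
$$ (K_u(p)-e(p))f(p)=w_q\,\vi(p)\;. $$
By Proposition~\ref{P:bloch}(2) and Lemma~\ref{L:max}, we have $\|f(p)\|\leq C\|w_q\|$ for $|p|\geq3\rho$. We rewrite the equation as
$$ K_0(p)f(p)=w_q+h(p)\qquad\text{with}\qquad h:=w_q(\vi-1)-(u-e)f\;. $$
Here $h=\sum_{s\geq1}h_sp^{-s}$, and $\|h_s\|\leq C(3\rho)^s\|w_q\|$ by Cauchy's inequality. The Fourier coefficient $(j,l)$ of the left-hand side has the factor $2j(p-p_{jl})$. For $|p_{jl}|\geq6\rho$ we may set $p=p_{jl}$, and we find
$$ |p_{jl}\,\wh w_q(j,l)|\leq\sum_{s\geq1}(6\rho)^{1-s}\,|\wh h_s(j,l)|\;. $$
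Taking the $\ell^2$-norm proves \eqref{eq:compact}, since the terms with $|p_{jl}|<6\rho$ contribute at most $(6\rho)^2\|w_q\|^2$.

Now $|\wh w_q(-j,-l)|=|\wh w_q(j,l)|$, and
$$ p_{jl}^2+p_{-j,-l}^2=\tfrac12\bigl(j^2+\omega^2l^2/j^2\bigr)\longrightarrow\infty\quad\text{as }|j|+|l|\to\infty\;. $$
So \eqref{eq:compact} shows that the unit ball of the real vector space $\{w_q\}$ is relatively compact in $L^2(\T)$. This space is therefore finite-dimensional. Thus the kernel of $q\mapsto w_q$ has finite codimension, and it contains monic polynomials of every large degree. For $q$ in the kernel, $W^{-1}A_qW$ commutes with $\calN$, so it has constant coefficients. Hence these $A_q$ commute with each other, and they act on $e^{ipx}\vi$ by Laurent series. Taking the mean over $\T$ shows that the series converge. They are real because $A_q$ is symmetric.
\end{proof}

\section{Removal of the non-real singularities}
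\label{Se:regular}

By Proposition~\ref{P:commuting} every limit potential is algebro-geometric, but its spectral curve might be singular. We now choose the kicks so as to prevent this.

For $\zeta=(k,E)\in\C^2$ with $\IM k\neq0$ put $\calT_u(\zeta):=K_u(k)+k^2-E$. This is a holomorphic family of Fredholm operators $\calD\to L^2(\T)$ of index $0$, and the adjoint of $\calT_u(\zeta)$ is $\calT_u(\bar\zeta)$. The elements $f$ of its kernel are smooth, and they correspond to the Bloch solutions $e^{ikx-iEy}f$ of $L_u\psi=0$.

\begin{Def}
A point $\zeta$ is \emph{regular} for such a family $\calT$ if $\calT(\zeta)$ is invertible, or if the kernels of $\calT(\zeta)$ and of its adjoint are spanned by single vectors $f$ and $f'$, and the $1$-form $(\mathrm{d}\calT(\zeta)f,f')$ is not zero.
\end{Def}

Regularity and the dimension of the kernel are unchanged if $\calT$ is multiplied on either side by an invertible holomorphic family.

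\begin{prop}
\label{P:regular}
The kicks can be chosen so that every $\zeta$ with $\IM k\neq0$ is regular for $\calT_u$, where $u$ is the limit potential.
\end{prop}

Two lemmas precede the proof. The first says that away from the real axis, the later corrections do not disturb the first order effect of a kick.

\begin{lem}
\label{L:kick}
Let $u$ be the limit potential of a sequence with only finitely many non-zero kicks, and let $w\in\Pot$ be a trigonometric polynomial. Put $t_\nu:=\eps_\nu^2/(1+|w|_{\kappa_0,0})$. For large $\nu$ let $\wt u$ be the limit potential obtained by inserting the kick $\vartheta_\nu=t_\nu w$. Then there are symbols $G,Z$ on $|\IM p|>\kappa_{\nu+1}$, with $G^{\pm1}$ and $[L_0,G]$ of finite norm, such that
$$ G^{-1}L_{\wt u}\,G=L_u+t_\nu w+Z\;,\qquad\sup_k\|Z[k]\|=o(t_\nu)\quad\text{as }\nu\to\infty\;. $$
\end{lem}

\begin{proof}
We mark the objects of the new sequence by a tilde. The function $w$ of Lemma~\ref{L:step} does not depend on the kick at the same stage, so $\wt u_{\nu+1}=u_{\nu+1}+t_\nu w$. Since $\eps_{\nu+1}^2=\eps_\nu^3$ and $\eps_{\nu+2}=\eps_\nu^{9/4}$, both $\kappa_{\nu+1}^{-c}\eps_{\nu+1}^2$ and $\delta_{\nu+2}$ are $o(t_\nu)$. Lemma~\ref{L:step}(2) at stage $\nu+1$ and \eqref{eq:limit} therefore give
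$$ e^{-X}L_u\,e^X=L_{u_{\nu+1}}+o(t_\nu)\;,\qquad e^{-\wt X}L_{\wt u}\,e^{\wt X}=L_{u_{\nu+1}}+t_\nu w+o(t_\nu) $$
with $X,\wt X=o(1)$. Take $G:=e^{\wt X}e^{-X}$.
\end{proof}

\begin{lem}
\label{L:products}
Let $u$ be a limit potential. Let $f_1,\dotsc,f_d$ and $f_1',\dotsc,f_d'$ be bases of the kernels of $\calT_u(\zeta)$ and $\calT_u(\bar\zeta)$, with $d\geq1$. Put $s:=1$ if $d=1$, and $s:=3$ if $d\geq2$. Then there are $s$ index pairs $(\alpha,\beta)$ and trigonometric polynomials $w_1,\dotsc,w_s\in\Pot\oplus\R$ such that the $s\times s$-matrix of the numbers $(w_if_\beta,f_\alpha')$ is invertible.
\end{lem}

\begin{proof}
The Bloch solutions belonging to $\zeta$ form a finite-dimensional space which is invariant under $A$. Hence they are annihilated by a monic polynomial in $A$. Together with $L_u\psi=0$, this gives linear ordinary differential equations in $x$ and in $y$ for a finite jet $(\psi,\partial_x\psi,\dotsc)$. So a non-zero element of the kernel cannot vanish on an open set. The same holds for $\bar\zeta$.

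In particular $f_1\overline{f_1'}$ has no zeros on some disc in $\T$. If $d\geq2$, then $\phi:=f_2/f_1$ and $\phi':=\overline{f_2'/f_1'}$ are non-constant on this disc. The functions $1,\phi,\phi',\phi\phi'$ span a space of dimension at least $3$. Otherwise $\phi'$ would be a non-constant affine function of $\phi$, and $\phi$ would satisfy a quadratic equation and be constant. Thus in each case $s$ of the products $f_\beta\overline{f_\alpha'}$ are linearly independent.

Each product has the form $\psi\,\overline{\psi'}$ with $L_u\psi=L_u\psi'=0$. Its $y$-derivative is therefore the $x$-derivative of a periodic function, so its $x$-mean is constant. Hence a linear combination of the products which is orthogonal to all trigonometric polynomials in $\Pot\oplus\R$ is zero. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:regular}]
For $d\geq2$ let $(\mathrm P_d)$ be the property $\dim\ker\calT_u(\zeta)<d$. Let $(\mathrm P_1)$ be the property that $\zeta$ is regular.

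\emph{Step 1. Reduction to matrices.}
Let $u$ be a limit potential with $\dim\ker\calT_u(\zeta_0)=d\geq1$. We apply the Lyapunov--Schmidt reduction at $\zeta_0$. For $\zeta$ in a polydisc $\calB$ around $\zeta_0$ and small bounded operators $H$, it replaces $\calT_u(\zeta)+H$ by a $d\times d$-matrix $M(\zeta,H)$ which is holomorphic in both arguments. The two have kernels of the same dimension, and with suitable bases the derivative of $M$ with respect to $H$ at $(\zeta_0,0)$ is $H\mapsto((Hf_\beta,f'_\alpha))$. For $d=1$, a point is regular if and only if it is not a zero of $M$ with vanishing differential. In particular the properties $(\mathrm P_d)$ are open in $\zeta$ and in the sup-norm of the potential.

Let $M^\flat\in\C^s$ consist of the entries selected by Lemma~\ref{L:products}. Let $J(\zeta,H)$ be the matrix of the derivatives of $M^\flat$ in the directions $w_1,\dotsc,w_s$. After shrinking $\calB$ and the neighbourhood of $H=0$, the matrices $J^{\pm1}$ are bounded. Let $\calB'$ be a smaller concentric polydisc.

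\emph{Step 2. One kick.}
Let $u'$ be any limit potential close to $u$ in the sup-norm, with finitely many non-zero kicks. We show that one more kick, at any sufficiently late stage $\nu$, achieves $(\mathrm P_d)$ on $\overline{\calB'}$.

For $\lambda\in\R^s\setminus\{0\}$ write $\sum_i\lambda_iw_i=w+c_0$ with $w\in\Pot$ and $c_0\in\R$. Apply Lemma~\ref{L:kick} to $u'$ and $w$, and put $t:=t_\nu$. The family $\calT_{\wt u}(k,E-tc_0)$ is then conjugate to $\calT_{u'}(k,E)+t\sum_i\lambda_iw_i+Z[k]$. For the latter family, the selected entries of the reduced matrix are
\begin{equation}
\label{eq:entries}
J(\zeta,u'-u)\,\bigl(m(\zeta)+t\lambda+o(t)\bigr)\;,\qquad m(\zeta):=(J^{-1}M^\flat)(\zeta,u'-u)\;.
\end{equation}
The error is holomorphic in $\zeta$ and uniform on $\calB$. It suffices to find $\lambda$ such that, for small $t$, this family has property $(\mathrm P_d)$ on a compact neighbourhood of $\overline{\calB'}$ in $\calB$. This is clear if $m\equiv0$. So let $m\not\equiv0$, and suppose that the property fails at points $\zeta_t$ of that neighbourhood, for a sequence $t\to0$. Then
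$$ m(\zeta_t)=-t\lambda+o(t)\;, $$
and we may suppose that $\zeta_t$ converges to a zero $\zeta_*$ of $m$.

If $d=1$, the differential of the bracket in \eqref{eq:entries} also vanishes at $\zeta_t$. So $\mathrm{d}m(\zeta_t)=o(t)$. This contradicts the gradient inequality of \textsc{{\L}ojasiewicz} \cite{Lo}, which implies $|m|\leq C|\mathrm{d}m|$ near a zero of a holomorphic function.

If $d\geq2$, consider the closure in $\calB\times\C\mathrm P^2$ of the graph of $\zeta\mapsto[m(\zeta)]$ over $\{m\neq0\}$. It is an irreducible analytic set of dimension $2$, and it contains $(\zeta_*,[\lambda])$. Its part over $\{m=0\}$ has dimension at most $1$. The image of that part in $\C\mathrm P^2$ is a countable union of points and complex curves, so it meets $\R\mathrm P^2$ in a set of measure zero. If we choose $[\lambda]$ outside this set, we again have a contradiction.

\emph{Step 3. Exhaustion.}
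Let $\mathcal K$ be a compact set of points $\zeta$ with $\IM k\neq0$. Let $u$ come from finitely many kicks, and let $d\geq1$ bound the dimension of the kernel on $\mathcal K$. The points of $\mathcal K$ where the dimension equals $d$ form a compact set, which we cover by finitely many polydiscs $\calB'$. On the rest of $\mathcal K$, property $(\mathrm P_d)$ already holds. We apply Step~2 to these polydiscs in turn. By \eqref{eq:limit}, all kicks from a stage $\nu$ onwards together change the limit potential by at most $4\delta_\nu$ in the sup-norm. So by choosing late stages we preserve what has already been achieved on compact sets. We obtain $(\mathrm P_d)$ on $\mathcal K$, and by descending induction on $d$ we obtain $(\mathrm P_1)$ on $\mathcal K$.

Finally we do this for an exhausting sequence of compact sets. After treating each of them, we admit further kicks only at stages so late that regularity on this set is preserved. The limit potential of the resulting sequence of kicks has the required property.
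\end{proof}

\section{The spectral data}
\label{Se:data}

It remains to read off the spectral data. We follow the classical theory of commuting operators of \textsc{Burchnall} and \textsc{Chaundy}, in the form given to it by Krichever \cite{Kr77}.

\begin{prop}
\label{P:data}
The potential $u$ of Proposition~\ref{P:regular} is a finite-gap potential.
\end{prop}

\begin{proof}
\emph{The curve.}
Let $A,B$ be as in Proposition~\ref{P:commuting}. Because $[L_u,A]=0$, the solutions of $L_u\psi=0$, $A\psi=a\psi$ on $\R^2$ form a space of dimension $n$ for every $a\in\C$. We identify it with $\C^n$ by means of $(\partial_x^m\psi(0,0))_{m<n}$. On this space $B$ acts by a matrix $B(a)$ which is polynomial in $a$. The translations by the two periods act by invertible matrices which are entire in $a$ and commute with $B(a)$.

For large $|a|$ we have the solutions
\begin{equation}
\label{eq:psi}
\psi=e^{ipx-i(p^2+e(p))y}\,\frac{\vi(x,y,p)}{\vi(0,0,p)}\;,
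\end{equation}
where $p$ runs through the $n$ large roots of $a(p)=a$. Their eigenvalues $b(p)$ are distinct, and they are permuted cyclically when $a$ goes around $\infty$. So the curve $\det(B(a)-b)=0$ is reduced and irreducible. Its normalization is completed to a compact Riemann surface $\Gamma$ by one point $\infty$, with local coordinate $1/p$. As $a(p)$ and $b(p)$ have real coefficients, complex conjugation induces an anti-holomorphic involution $\tau$ of $\Gamma$ with $p\circ\tau=\bar p$.

The eigenlines of $B(a)$ extend to a holomorphic line bundle on $\Gamma\setminus\{\infty\}$. We let $\Psi(x,y,P)$ denote a local holomorphic section of it without zeros. It is a Bloch solution, whose multipliers $\mu_1=e^{2\pi ik}$ and $\mu_2=e^{-iTE}$ are holomorphic on $\Gamma\setminus\{\infty\}$. Near $\infty$ we may take $k=p$ and $E=p^2+e(p)$. By analytic continuation, $\mu_i\circ\tau=1/\bar\mu_i$ holds everywhere. The function $\psi:=\Psi(x,y,\cdot)/\Psi(0,0,\cdot)$ is meromorphic on $\Gamma\setminus\{\infty\}$ and extends \eqref{eq:psi}. Its poles are bounded by the divisor $\mathfrak D$ of the zeros of $\Psi(0,0,\cdot)$, which is finite because $\vi(\infty)=1$.

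\emph{The real locus.}
The function $\IM k$ is well-defined and harmonic on $\Gamma\setminus\{\infty\}$, and it vanishes on $\Gamma_\R$. Conversely, if $k(P)$ is real, then $a(P)$ and $b(P)$ are real, because $A$ and $B$ are symmetric. So $P\in\Gamma_\R$, unless $P$ lies over one of the finitely many singular points of the plane curve. The zero set of $\IM k$ has no isolated points, so there are no exceptions. Thus $\Gamma_\R$ divides $\Gamma$ into the parts $\Gamma_\pm:=\{\pm\IM k>0\}$. Since $\Gamma_\R$ is a smooth curve, $\mathrm{d}k$ has no zeros on it, and $\mathrm{d}k$ is positive along $\partial\Gamma_+$.

\emph{The differential.}
The function $\psi(P)\overline{\psi(\tau P)}$ is periodic, and we define
$$ \Omega:=\frac{\mathrm{d}k}{\int_\T\psi(P)\,\overline{\psi(\tau P)}}=\Psi(0,0,P)\,\overline{\Psi(0,0,\tau P)}\cdot\frac{\mathrm{d}k}{\beta(P)}\;,\qquad\beta(P):=\int_\T\Psi(P)\,\overline{\Psi(\tau P)}\;. $$
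By \eqref{eq:psi}, $\Omega$ is a meromorphic differential on $\Gamma$ with a double pole at $\infty$. It is non-negative on $\partial\Gamma_+$. We show that $\mathrm{d}k/\beta$ has neither zeros nor poles. On $\Gamma_\R$ this is clear, because there $\beta=\|\Psi\|^2>0$ and $\mathrm{d}k\neq0$.

Let $P_0\notin\Gamma_\R$. The point $(k,E)(P_0)$ is regular. So near it, the points $\zeta$ with non-trivial kernel form a smooth curve, and the kernels form a holomorphic line bundle on that curve. The operators $A$ and $B$ act on the corresponding Bloch solutions by scalars, so $(a,b)$ is a function of $(k,E)$ near $P_0$. Hence the map $P\mapsto(k,E)$ into this smooth curve is injective on a punctured neighbourhood of $P_0$. It follows that $\mathrm{d}k$ and $\mathrm{d}E$ do not both vanish at $P_0$.

Let $f$ and $f'$ be the periodic factors of $\Psi(P)$ and $\Psi(\tau P)$, so that $\beta=(f,f')$. We differentiate $\calT_u(k,E)f=0$ along $\Gamma$ and take the inner product with $f'$. This gives
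$$ \alpha\,\mathrm{d}k=\beta\,\mathrm{d}E\qquad\text{with}\qquad\alpha:=2\,((D_x+k)f,f')\;. $$
By regularity, $\alpha$ and $\beta$ do not both vanish at $P_0$. Therefore $\mathrm{d}k/\beta=\mathrm{d}E/\alpha$ is holomorphic and non-zero at $P_0$.

Hence the divisor of $\Omega$ is $\mathfrak D+\tau\mathfrak D-2\infty$, and so the degree of $\mathfrak D$ is the genus of $\Gamma$. We have obtained real spectral data.

\emph{The potential.}
Since $e(\infty)=0$, Equation~\eqref{eq:psi} shows that $\psi$ is the function of Theorem~\ref{T:known} at $t=0$. The equation $L_u\psi=0$ gives $u=2i\,\partial_x\xi$. For every $t$, the uniqueness in Theorem~\ref{T:known} implies
$$ \psi(x+2\pi,y,t)=\mu_1\,\psi(x,y,t)\;,\qquad\psi(x,y+T,t)=\mu_2\,\psi(x,y,t)\;. $$
So $\xi$ is periodic in $x$, and it changes by a constant under $y\mapsto y+T$. Therefore the finite-gap solution lies in $\Pot$ for all $t$.
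\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The trigonometric polynomials are dense in $\Pot$. Let $v$ be one of them, and let $m$ be given. Choose $N\geq2m+2c+2$. For every large $\Lambda$, Propositions~\ref{P:regular} and \ref{P:data} give a finite-gap potential $u$, and $\|u-v\|_{C^m}\leq C_m\Lambda^{-2}$ holds by \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
\emph{For (1).} This follows from Theorems~\ref{T:main} and \ref{T:known}.

\emph{For (2).} Let $u$ be a finite-gap solution with values in $\Pot$. The difference $h:=u-v$ satisfies
$$ h_t=-h_{xxx}+3\,\partial_x^{-1}h_{yy}+6(vh)_x+6hh_x\;. $$
Hence $\frac{\mathrm{d}}{\mathrm{d}t}\|h\|^2=6\int_\T v_xh^2$, and so $\|h(t)\|\leq e^{3t\|v_x\|_\infty}\|h(0)\|$. By Theorem~\ref{T:main} we can make $\|h(0)\|$ arbitrarily small.
\end{proof}

\part{Perspectives}

\section{Perspectives}

Theorem~\ref{T:main} shows that the resonances of the periodic KP-I equation do not prevent its finite-dimensional invariant tori from being dense in the phase space. So whatever the non-integrability discussed in \cite{KN} consists in, it is not a shortage of finite-gap solutions.

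The approximation in Corollary~\ref{C:main}(2) holds on bounded time intervals only. We have not constructed action-angle variables, and we make no claim about the long-time behavior of a general solution. A natural next step would be to describe the spectral data of a general potential as a limit of the data found in Section~\ref{Se:data}. This would require an understanding of the curve inside the block $|\RE p|\leq R$, where the present method deliberately leaves all gaps open.

\begin{thebibliography}{99}

\bibitem{DN} B.~A.~Dubrovin, S.~M.~Natanzon, \emph{Real theta-function solutions of the Kadomtsev--Petviashvili equation}, Math. USSR Izv. \textbf{32} (1989), 269--288.

\bibitem{Klein} S.~Klein, \emph{A spectral theory for simply periodic solutions of the sinh-Gordon equation}, arXiv:1607.08792.

\bibitem{Kr77} I.~M.~Krichever, \emph{Methods of algebraic geometry in the theory of non-linear equations}, Russian Math. Surveys \textbf{32}:6 (1977), 185--213.

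\bibitem{Kr89} I.~M.~Krichever, \emph{Spectral theory of two-dimensional periodic operators and its applications}, Russian Math. Surveys \textbf{44}:2 (1989), 145--225.

\bibitem{KN} I.~M.~Krichever, S.~P.~Novikov, \emph{Periodic and almost-periodic potentials in inverse problems}, Inverse Problems \textbf{15} (1999), R117--R144.

\bibitem{LYY} H.~Liu, Z.~You, X.~Yuan, \emph{A parameterization of small-amplitude KP finite-gap solutions via classical Schottky uniformization and persistence of one- and two-gap solutions}, arXiv:2608.20721.

\bibitem{Lo} S.~{\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES, 1965.

\bibitem{MO} V.~A.~Marchenko, I.~V.~Ostrovskii, \emph{Approximation of periodic by finite-zone potentials}, Selecta Math. Soviet. \textbf{6} (1987), 101--136.

\bibitem{Mo66} J.~Moser, \emph{A rapidly convergent iteration method and non-linear differential equations II}, Ann. Scuola Norm. Sup. Pisa \textbf{20} (1966), 499--535.

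\bibitem{Mo67} J.~Moser, \emph{Convergent series expansions for quasi-periodic motions}, Math. Ann. \textbf{169} (1967), 136--176.

\bibitem{PS} U.~Pinkall, I.~Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. \textbf{130} (1989), 407--451.

\bibitem{SW} G.~Segal, G.~Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES \textbf{61} (1985), 5--65.

\bibitem{ZS} V.~E.~Zakharov, E.~I.~Schulman, \emph{On additional motion invariants of classical Hamiltonian wave systems}, Physica D \textbf{29} (1988), 283--320.

\bibitem{ZSh} V.~E.~Zakharov, A.~B.~Shabat, \emph{A scheme for integrating the nonlinear equations of mathematical physics by the method of the inverse scattering problem I}, Funct. Anal. Appl. \textbf{8} (1974), 226--235.

\end{thebibliography}

\end{document}
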